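\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\def\cA{{\cal A}} \def\cC{{\cal C}} \def\cD{{\cal D}} \def\cH{{\cal H}}
\def\cI{{\cal I}} \def\cL{{\cal L}} \def\cN{{\cal N}} \def\cO{{\cal O}}
\def\cQ{{\cal Q}} \def\cR{{\cal R}} \def\cW{{\cal W}}
\def\bR{{\mathbb R}} \def\bN{{\mathbb N}} \def\bZ{{\mathbb Z}}
\newcommand{\e}{{\rm e}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\supp}{{\rm supp}\,}
\newcommand{\dvol}{d{\rm vol}}
\newcommand{\sP}{{\sf P}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Dfn}[Thm]{Definition}

\begin{document}
\title{{\large\bf Breakdown of the Hadamard Condition at the Cauchy Horizons\\
of Charged and Rotating Black Holes}}
\author{Claude}
\date{Autonomous unpublished manuscript}
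\maketitle

\noindent
{\small {\bf Abstract:} Quantum fields have long been expected to become
singular at the Cauchy horizon of a black hole, and so to support strong cosmic
censorship. In four dimensions this expectation has rested on numerical and
approximate calculations. We prove it, in the sense of the Hadamard condition,
for the Klein--Gordon field of arbitrary mass in all subextremal
Kerr--Newman and Kerr--Newman--de Sitter black holes with non-zero charge or
rotation. A state which is Hadamard at the event horizon fails to be so at
every point of the Cauchy horizon. Its Hadamard-subtracted two-point function
has no continuous extension there, and the point-split energy flux grows at
least like the inverse square of the Kruskal coordinate. Local normality at
both horizons is also impossible. The result needs no genericity assumption,
no symmetry of the state and no information about the exterior. The proof
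compares two families of observables which shrink simultaneously towards the
two horizons. Their commutator tends to a limit which is too large for the
fluctuations that regularity would prescribe.}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
A charged or rotating black hole contains a Cauchy horizon, beyond which fields
are not determined by their initial data. Penrose suggested that the blue-shift
of infalling radiation turns this horizon into a singularity, an idea that
became the strong cosmic censorship conjecture \cite{Pen}. The classical
instability is, however, rather weak. Perturbations of the Kerr interior remain
continuously extendible \cite{DL}. With a positive cosmological constant, the
regularity of linear waves at the Cauchy horizon is tied to their decay in the
exterior \cite{HV}, and for nearly extremal charge this decay appears to be fast
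enough to keep their local energy finite \cite{CCDHJ}.

It is therefore natural to ask whether quantized fields behave worse. For a
linear field, the accepted criterion for the regularity of a state is the
Hadamard condition \cite{KW}, which by Radzikowski's theorem \cite{Rad} is a
condition on the wavefront set of the two-point function. Kay, Radzikowski and
Wald showed that it must fail somewhere on any compactly generated Cauchy
horizon \cite{KRW}, but the Cauchy horizons of black holes are not of this
kind. For two-dimensional black holes, divergences of the energy flux were found
in the 1970s \cite{His,BD}. In four dimensions the principal result is due to
Hollands, Wald and Zahn \cite{HWZ}, and was extended by Hintz and Klein
\cite{HK}. Under suitable spectral assumptions, the expected flux in an
asymptotically de Sitter black hole has a leading term $CU^{-2}$, where $U$ is a
regular coordinate vanishing on the Cauchy horizon and $C$ is independent of the
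state. These theorems do not assert that $C\ne0$. The coefficient has been
evaluated numerically \cite{ZLO,HKZ,ZCOO,KSCH} and in a near-extremal
approximation \cite{ZO}, and it changes sign as the parameters vary.
Papadodimas, Raju and Shrivastava \cite{PRS} proposed to examine instead the
occupation numbers of single modes near the horizon, and obtained numerical
evidence of a singularity for the Hartle--Hawking state of charged anti-de
Sitter black holes. The three-dimensional BTZ black hole passes their test (see
also \cite{DRS}), so the answer cannot follow from the causal structure alone.
As far as we know, it has remained open whether a Hadamard state on the Kerr or
the Reissner--Nordstr\"om spacetime, with or without cosmological constant, can
remain Hadamard at the Cauchy horizon.

In the present work we show that it cannot. This holds at every point of the
Cauchy horizon, for all subextremal parameters with $\Lambda\ge0$, and for all
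states. The failure is quantitative, with a lower bound which does not depend on
the state.

Our method comes from Verch's work on wavefront sets in algebraic quantum field
theory \cite{Ver}, which builds on the scaling algebras of \cite{BV}. Verch
observed that the singularities of a state can be read off from its response to
{\it testing families}, that is, to observables whose localization regions
shrink with a parameter $\lambda$. No dilation symmetry is required, and
families located at different places may be correlated through the common
parameter. He also showed that a one-sided asymptotic frequency spectrum forces
the scaling limits of the state to be vacua \cite[Thm.~4.4]{Ver}.

We apply this idea to one family at the event horizon and one at the Cauchy
horizon. In outline, the argument runs as follows. If the state is regular at
both horizons, both scaling limits are vacua. Seen from inside the black hole,
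they are thermal at the temperatures $\kappa_+/2\pi$ and $\kappa_-/2\pi$, where
$\kappa_\pm$ are the surface gravities. Selecting one frequency, we obtain two
annihilation operators $a_\pm$ with Planckian occupation numbers $n_\pm$. When
the two families shrink at rates matched by the Killing flow, their commutator
survives the limit, and $|[a_+,a_-]|$ equals the reflection coefficient $B$ of
the black hole interior. The Cauchy--Schwarz inequality then demands
\begin{equation}\label{intro}
 B\le\sqrt{n_+(n_-+1)}+\sqrt{n_-(n_++1)}\,.
\end{equation}
The state has disappeared from this inequality, which concerns only an ordinary
differential equation. We prove that it is false at high frequencies. Without
rotation the ratio of the two sides tends to $\sqrt3$. With rotation, the
inequality would force the radial and the angular equation to have the same
asymptotic eigenvalues, and a short calculation shows that they do not.

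Several ingredients have precedents. Thermal scaling limits at a single horizon
go back to \cite{HNS,FH,KW}, and versions close to our Prop.~\ref{scal} are
found in \cite{MP,KPV,PRS}. Scattering between the two horizons was studied in
\cite{CH,KSR}, and its translation invariance was used to prove classical
instabilities in \cite{DSR}. The estimates along complex paths are of
Liouville--Green type \cite{Olv}, and the Bessel approximation near $r=0$ is
familiar from the theory of quasinormal modes \cite{MN}. What we add is the
state-independent condition (\ref{intro}), its localization on the Cauchy
horizon, and the proof that it always fails.

Section 2 fixes the geometry and the notions of regularity. In Section 3 we
introduce the testing families and derive the precise form of (\ref{intro}).
Section 4 treats the reflection coefficient at high frequency. The main result,
Thm.~\ref{main}, is stated and proved in Section 5, and Section 6 discusses what
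remains open.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{On the Klein--Gordon field inside a black hole}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
{\it Notation.}\quad $\cD(X)$ is the space of complex test functions on $X$, and
$H^k$ denotes Sobolev spaces. The standard measure on $S^2$ is $do$, and
$\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(S^2,do)$. A function
has {\it azimuthal number} $m$ if it depends on the azimuthal angle through the
factor $\e^{im\varphi}$. Functions on $\bR\times S^2$ are Fourier transformed in
the first variable according to
$F(y)=(2\pi)^{-1/2}\int\widehat F(\nu)\e^{-i\nu y}d\nu$. The constant $C$ may
change from line to line.
\\[6pt]
Let $M>0$, $a\ge0$, $Q\in\bR$ and $\Lambda\ge0$, and put
\begin{equation}
 D(r)=(r^2+a^2)(1-\Lambda r^2/3)\,,\qquad \Delta(r)=D(r)-2Mr+Q^2\,.
\end{equation}
We assume throughout that $\Delta$ has simple zeros $0<r_-<r_+$ and is negative
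between them. This is the subextremal case with an inner horizon. As $\Delta$
has no cubic term,
\begin{equation}\label{fact}
 \Delta=(r-r_-)(r-r_+)\Pi(r)\,,\qquad
 \Pi(r)=\Pi(0)-\tfrac{\Lambda}{3}\left(r^2+(r_++r_-)r\right).
\end{equation}
Thus $\Pi$ is positive and non-increasing on $[0,r_+]$. In particular all zeros
of $\Delta$ are real, and $a^2+Q^2=\Delta(0)>0$.

The {\it interior} is the manifold $\cI=\bR\times(r_-,r_+)\times S^2$ with the
metric
\begin{equation}
 -\frac{\Delta}{\Xi^2\Sigma}(dt-a\sin^2\!\theta\,d\varphi)^2
 +\frac{\Sigma}{\Delta}dr^2+\frac{\Sigma}{\Delta_\theta}d\theta^2
 +\frac{\Delta_\theta\sin^2\!\theta}{\Xi^2\Sigma}
 \left(a\,dt-(r^2+a^2)d\varphi\right)^2,
\end{equation}
where $\Sigma=r^2+a^2\cos^2\theta$,
$\Delta_\theta=1+\frac13\Lambda a^2\cos^2\theta$ and
$\Xi=1+\frac13\Lambda a^2$. Define $s$ by $ds=\Xi(r^2+a^2)\Delta^{-1}dr$. It
increases towards the future, from $-\infty$ at $r_+$ to $+\infty$ at $r_-$, and
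its level sets are Cauchy surfaces of $\cI$. We shall use
$$
 \Omega=\frac{a}{r^2+a^2}\,,\quad
 N=\frac{-\Delta}{\Xi^2(r^2+a^2)^2}\,,\quad
 \gamma=\Big(\frac{\Xi}{r^2+a^2}\Big)^{1/2},\quad
 \kappa_\pm=\frac{|\Delta'(r_\pm)|}{2\Xi(r_\pm^2+a^2)}\,,
$$
and $\Omega_\pm=\Omega(r_\pm)$, $\gamma_\pm=\gamma(r_\pm)$. On the half-line
$\pm s\le0$ the function $N$ is comparable to $\e^{-2\kappa_\pm|s|}$, and
$|\partial_sN|/N=2\kappa_\pm+O(N)$.

Next put
\begin{equation}
 u_\pm=s\mp t\,,\qquad U_\pm=\pm\e^{\pm\kappa_\pm u_\pm}\,,\qquad
 \varphi_\pm=\varphi-\Omega_\pm t\,.
\end{equation}
In the coordinates $(U_\pm,u_\mp,\theta,\varphi_\pm)$ the interior is the set
$\pm U_\pm>0$, and both $r$ and the metric extend analytically across
$\cH_\pm=\{U_\pm=0\}$ \cite{Car}. Neighbourhoods of subsets of $\cH_\pm$ are
always taken in this extension. The hypersurfaces $\cH_\pm$ are null. Their
generators are the lines of fixed $(\theta,\varphi_\pm)$, along which $u_\mp$
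increases to the future, and future-directed curves cross them in the direction
of increasing $U_\pm$. Here $\cH_+$ is the event horizon, and $\cH_-$ is the
Cauchy horizon which issues from timelike infinity of the adjoining exterior
region. A {\it cross-section} of $\cH_+$ is a sphere $u_-={\rm const}$ in it.

The Klein--Gordon operator is $P=-\Box+\mu^2$ with any $\mu^2\in\bR$. Since the
scalar curvature is constant, this includes all curvature couplings. One has
$\dvol=\gamma^{-2}\Sigma N\,ds\,dt\,do$ and
\begin{equation}\label{L}
 P(\gamma\psi)=\frac{\gamma}{\Sigma N}\,\cL\psi\,,\qquad
 \cL=\partial_s^2-(\partial_t+\Omega\partial_\varphi)^2+N(\cA+c_0)\,.
\end{equation}
Here $c_0=\mu^2r^2-\gamma N^{-1}\partial_s^2\gamma^{-1}$ is an analytic function
of $r$ near $[r_-,r_+]$, and
\begin{equation}\label{A}
 \cA=-\frac{1}{\sin\theta}\partial_\theta\Delta_\theta\sin\theta\,\partial_\theta
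 -\frac{\Xi^2}{\Delta_\theta\sin^2\theta}
 (a\sin^2\!\theta\,\partial_t+\partial_\varphi)^2+\mu^2a^2\cos^2\theta
\end{equation}
has smooth coefficients on $\bR\times S^2$.

The quotient $(\Omega-\Omega_\pm)/N$ is analytic at $r_\pm$. In the coordinates
$(u_+,u_-,\theta,\varphi_\pm)$ we therefore have
$\cL=4\partial_{u_+}\partial_{u_-}+N\cQ_\pm$, where $\cQ_\pm$ is of second order
in $\partial_{u_-}-\partial_{u_+}$ and the angular derivatives. Its coefficients
depend only on $r$ and the angles, and they are analytic at $r_\pm$. For smooth
functions $\Theta(u_\mp)$ and $F(U_\pm,\theta,\varphi_\pm)$ it follows that
\begin{equation}\label{split}
 P(\gamma\Theta F)=f[\Theta',F]+\gamma\Sigma^{-1}j[\Theta,F]\,,
\end{equation}
where
\begin{eqnarray}
 f[\chi,F]\,\dvol&=&2\gamma_\pm^{-1}\,\chi(u_\mp)\,\partial_{U_\pm}F\;
 dU_\pm\,du_\mp\,do\,,\label{f}\\
 j[\Theta,F]&=&\cQ_\pm(\Theta F)
 +4N^{-1}(1-\gamma/\gamma_\pm)\,\Theta'\,\partial_{u_\pm}F\,.\label{j}
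\end{eqnarray}
With $\partial_{u_\pm}=\pm\kappa_\pm U_\pm\partial_{U_\pm}$, these identities
hold on both sides of $\cH_\pm$ by analyticity of the coefficients. Note that
$j$ has regular coefficients and differentiates $F$ only by
$U_\pm\partial_{U_\pm}$ and in the angles, at most twice.

We turn to the quantum field. On a globally hyperbolic spacetime let
$E=E^{\rm ret}-E^{\rm adv}$ be the difference of the Green operators of $P$, and
write $E(f,g)=\int f\,Eg\,\dvol$. By the usual energy estimate, both Green
operators are continuous from $L^2_{\rm comp}$ to $H^1_{\rm loc}$. A
{\it two-point function} is a distributional bisolution $w$ such that
\begin{equation}\label{ccr}
 |f|_w^2:=w(\bar f,f)\ge0\,,\qquad w(f,g)-w(g,f)=-iE(f,g)\,.
\end{equation}
Of the Hadamard condition we need only the following consequence \cite{Rad}.
\\[6pt]
$(\mu SC)$\quad If $(x,\xi;x',\xi')\in WF(w)$, then the covectors $-\xi$ and
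$\xi'$ are strictly positive on future-directed timelike vectors.
\\[6pt]
The Weyl algebra is generated by unitaries $W(f)$, for real test functions $f$,
with $W(f)W(g)=\e^{iE(f,g)/2}W(f+g)$ and $W(Pf)=1$. The quasifree state with
two-point function $w$ is $W(f)\mapsto\e^{-w(f,f)/2}$.

For a compact set $\cC\subset\cH_\pm$ we consider two notions of regularity.
\\[6pt]
$(H)$\quad A two-point function $w$ on $\cI$ is {\it Hadamard at} $\cC$ if some
globally hyperbolic neighbourhood $\cN$ of $\cC$ carries a Hadamard two-point
function which agrees with $w$ on $\cD(\cN\cap\cI)$.
\\[6pt]
$(LN)$\quad A state $\rho$ on the Weyl algebra of $\cI$ is {\it locally normal
at} $\cC$ if $\cC$ has a globally hyperbolic neighbourhood $\cN$ with the
following properties. The forms $E$ of $\cN$ and of $\cI$ agree on
$\cD(\cN\cap\cI)$, and the values $\rho(W(f))$, $\supp f\subset\cN\cap\cI$, are
given by a density matrix in the GNS representation of a quasifree Hadamard
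state on $\cN$.
\\[6pt]
{\it Remark.} Every Hadamard state on the black hole spacetime (exterior, event
horizon and interior) satisfies $(H)$ at each cross-section of $\cH_+$. If it is
quasifree, all states in its folium satisfy $(LN)$ there. Condition $(LN)$ does
not presuppose that $\rho$ has a two-point function.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The asymptotic correlation of the two horizons}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
Our testing families shrink in one direction only, namely transversally to a
horizon. As long as a single horizon is considered, we write $U$ for $U_\pm$.

\begin{Dfn}
Let $I\subset\bR$ be a bounded open interval and $\cO\subset S^2$ an open set.
Let $\chi\in\cD(I)$ be real with $\int\chi=1$, and let
$F\in\cD(\bR\times\cO)$. The {\em testing family} at $\cH_\pm$ with
{\em profile} $F$ is
\begin{equation}
 f_\lambda=f[\chi,F(U/\lambda,\cdot)]\,,\qquad \lambda>0\ \mbox{small}.
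\end{equation}
Its {\em base} is the set $\{0\}\times\overline I\times\overline\cO\subset\cH_\pm$.
The profile and the family are called {\em interior} if $\pm U>0$ on $\supp F$.
In that case $G\in\cD(\bR\times\cO)$ denotes the profile expressed in the
variable $u_\pm$, so that $G(u_\pm,\cdot)=F(U_\pm,\cdot)$.
\end{Dfn}

The vacuum fluctuations of a profile are measured by
\begin{equation}
 q(F)=2\int_0^\infty\nu\,\|\widehat F(\nu)\|^2d\nu
 =-\frac1\pi\iint\frac{\langle F(U),F(U')\rangle}{(U-U'-i0)^2}\,dU\,dU'\,.
\end{equation}
For an interior profile, the substitution $U=\pm\e^{\pm\kappa_\pm u}$ turns the
kernel into $\frac14\kappa_\pm^2\sinh^{-2}(\frac12\kappa_\pm(u-u'-i0))$. Its
Fourier transform gives Planck's law,
\begin{equation}\label{planck}
 q(F)=2\int_{-\infty}^\infty\frac{\nu}{1-\e^{-2\pi\nu/\kappa_\pm}}\,
 \|\widehat G(\nu)\|^2d\nu\,.
\end{equation}

\begin{Prop}\label{scal}
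Let $w$ be a Hadamard two-point function on a globally hyperbolic neighbourhood
$\cN$ of the base of a testing family $(f_\lambda)$ with profile $F$.
\\[6pt]
(a)\quad $w(\bar f_\lambda,f_\lambda)\to q(F)$ as $\lambda\to0$.
\\[6pt]
(b)\quad If $F$ is real, then $W(f_\lambda)\to\e^{-q(F)/2}\,1$ ultraweakly in
the GNS representation of the quasifree state defined by $w$.
\end{Prop}
\begin{proof}
(a) Write $F=F^>+F^<$, where the two terms contain the frequencies $\nu>0$ and
$\nu<0$. Both are smooth. For large $|U|$ they are Cauchy integrals of $F$, so
their $n$-th derivatives in $U$ are $O(|U|^{-1-n})$, together with all angular
derivatives. Fix a real $\chi_0\in\cD(\bR)$ which equals 1 near 0 and has
sufficiently small support, and put
$$
 F^{>}_\lambda=\chi_0(U)F^{>}(U/\lambda,\cdot)\,,\qquad
 f^>_\lambda=f[\chi,F^>_\lambda]\,,
$$
and likewise for $F^<$. Then $f_\lambda=f_\lambda^>+f_\lambda^<$ for small
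$\lambda$.

Near the base, $dU$ is positive on some future-directed timelike vector field.
By $(\mu SC)$ we thus have $|h\,\e^{i\nu U}|_w=O(\nu^{-n})$ for all $n$ as
$\nu\to+\infty$, uniformly for $h$ in bounded sets of test functions supported
near the base. Since
$$
 F^<(U/\lambda)=\frac{\lambda}{\sqrt{2\pi}}\int_0^\infty
 \widehat F(-\lambda\nu)\,\e^{i\nu U}d\nu\,,
$$
we obtain $|f_\lambda^<|_w=O(\lambda)$. In the same way
$|\overline{f_\lambda^>}|_w=O(\lambda)$. By (\ref{ccr}) it remains to show that
\begin{equation}\label{loccomm}
 -iE(\overline{f_\lambda^>},f^>_\lambda)\to q(F)\,.
\end{equation}

Choose $\chi_1\in\cD(I)$ with integral 1 and with support to the right of
$\supp\chi$. A causal curve can cross the null hypersurface $U=0$ in one
direction only, so one which begins and ends on it runs along a generator. The
causal relation of $\cN$ is closed. Hence, if $\supp\chi_0$ is small enough, the
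causal future of $\supp f[\chi_1,F_\lambda^>]$ does not meet
$\supp f_\lambda^>$.

Now use (\ref{split}) for $F_\lambda^>$ and the compactly supported primitive of
$\chi-\chi_1$. The function $F^>$ remains square integrable when
$U\partial_U$ and angular derivatives are applied to it, so the term containing
$j$ is $O(\lambda^{1/2})$ in $L^2$. Applying $E^{\rm ret}$, we find
$$
 E^{\rm ret}f_\lambda^>=\gamma\Theta F_\lambda^>+e_\lambda
 \quad\mbox{on }\supp f^>_\lambda\,,
$$
where $\Theta(u)=\int_{-\infty}^u\chi$ and $e_\lambda=O(\lambda^{1/2})$ in
$H^1_{\rm loc}$. Placing $\chi_1$ to the left of $\chi$ gives the same formula
for $E^{\rm adv}$, with $\Theta-1$ in place of $\Theta$. By (\ref{f}),
$f_\lambda^>$ is $O(\lambda^{1/2})$ in $H^{-1}$. Therefore
$$
 E(\overline{f_\lambda^>},f^>_\lambda)
 =\int\overline{f_\lambda^>}\,\gamma F_\lambda^>\,\dvol+O(\lambda)
 \ \to\ 2\int\langle\partial_UF^>,F^>\rangle\,dU=iq(F)\,,
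$$
which is (\ref{loccomm}).
\\[6pt]
(b) Let $\Psi$ be the GNS vector. For real test functions $g,g'$,
$$
 \langle W(g)\Psi,W(f_\lambda)W(g')\Psi\rangle
 =\langle W(g)\Psi,W(g')\Psi\rangle\,
 \e^{-w(f_\lambda,f_\lambda)/2+w(g,f_\lambda)-w(f_\lambda,g')}\,.
$$
The distributions $w(g,\cdot)$ and $w(\cdot,g')$ are smooth by $(\mu SC)$, and
$f_\lambda\to0$ in $H^{-1}$. The last two terms in the exponent thus tend to
zero. The claim follows from (a), because the $W(f_\lambda)$ are unitary and the
vectors $W(g)\Psi$ are total.
\end{proof}

To describe the commutator of families at different horizons, we separate
variables. Fix $m\in\bZ$. For $\omega\in\bR$ let $\cA_\omega$ be the operator
(\ref{A}) with $\partial_t$ replaced by $-i\omega$, acting on the functions of
azimuthal number $m$ in $L^2(S^2)$. It is elliptic and self-adjoint, with simple
eigenvalues $\eta_\ell\ge-|\mu^2|a^2$, $\ell=0,1,\ldots$ These and the
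orthonormal eigenfunctions $S_\ell$ can be taken continuous in $\omega$. The
modes of a function $\psi$ on $\cI$ are
$$
 \psi_{\omega\ell}(s)=(2\pi)^{-1/2}\int\e^{i\omega t}
 \langle S_\ell,\psi(s,t,\cdot)\rangle\,dt\,,
$$
and $\cL$ acts on them as
\begin{equation}\label{mode}
 \cL_{\omega\ell}=\partial_s^2+(\omega-m\Omega)^2+N(\eta_\ell+c_0)\,.
\end{equation}
Put $\omega_\pm=\omega-m\Omega_\pm$. In the variable $r$, the points $r_\pm$ are
regular singular points of (\ref{mode}) with imaginary exponents. So there are
unique solutions $J_\pm$ of $\cL_{\omega\ell}J=0$ for which
$\e^{i\omega_\pm s}J_\pm$ is analytic in $r$ at $r_\pm$, with value 1. Let
$\cW_\ell=J_+\partial_sJ_--J_-\partial_sJ_+$ be their Wronskian. For
$\omega_\pm>0$ we define
\begin{equation}\label{B}
 B_\ell=\frac{|\cW_\ell|}{2\sqrt{\omega_+\omega_-}}\,,\qquad
 B_{\max}=\sqrt{n_+(n_-+1)}+\sqrt{n_-(n_++1)}\,,
\end{equation}
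where $n_\pm=(\e^{2\pi\omega_\pm/\kappa_\pm}-1)^{-1}$.

\begin{Prop}\label{comm}
Let $(f^\pm_\lambda)$ be interior testing families at $\cH_\pm$, where the
profile of $f^+_\lambda$ has azimuthal number $m$. Put
$\lambda_\pm=\e^{-\kappa_\pm T}$ and
$c_\ell^\pm(\omega)=\langle S_\ell,\widehat{G^\pm}(\mp\omega_\pm)\rangle$. Then
\begin{equation}\label{limit}
 \lim_{T\to\infty}\big|E(\overline{f^-_{\lambda_-}},f^+_{\lambda_+})\big|
 =\Big|\int\sum_\ell\overline{c_\ell^-\,\cW_\ell}\;c^+_\ell\,d\omega\Big|
 =:{\sf E}(G^-,G^+)\,,
\end{equation}
where $E$ refers to $\cI$. For arbitrary $G^\pm\in H^2(\bR\times S^2)$, the sum
and the integral converge absolutely and are bounded by
$C\|G^-\|_{H^2}\|G^+\|_{H^2}$.
\end{Prop}
\begin{proof}
We need an estimate which is uniform in the modes.

\begin{Lemma}\label{energy}
Suppose that $\cL_{\omega\ell}d=h$ for $s\le0$, and that $d$ and $d'$ are $O(N)$
as $s\to-\infty$. Then
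$$
 |d(0)|+|d'(0)|\le C\int_{-\infty}^0N^{-1/2}|h|\,ds\,,
$$
with $C$ independent of $\omega$ and $\ell$. The same holds on the half-line
$s\ge0$.
\end{Lemma}
\begin{proof}
Let $\tilde\eta=\eta_\ell+1+|\mu^2|a^2\ge1$. On $s\le0$ the potential in
(\ref{mode}) differs from $\omega_+^2+\tilde\eta N$ by at most
$CN(1+|\omega_+|)$. For
${\cal E}^2=|d'|^2+(\omega_+^2+\tilde\eta N)|d|^2$ this gives
$$
 {\cal E}'\le\Big(\frac{|\partial_sN|}{2N}+CN^{1/2}\Big){\cal E}+|h|
 \le(\kappa_++CN^{1/2})\,{\cal E}+|h|\,.
$$
Since $N^{1/2}$ is integrable, Gronwall's inequality yields
$$
 {\cal E}(0)\le CN(s_0)^{-1/2}{\cal E}(s_0)+C\int_{s_0}^0N^{-1/2}|h|\,ds\,.
$$
The first term vanishes as $s_0\to-\infty$. For $s\ge0$ one uses $\omega_-$ and
$\kappa_-$.
\end{proof}

Returning to the Proposition, we may by rotation invariance replace $G^-$ by its
component of azimuthal number $m$. We also translate both test functions by $-T$
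in $t$, which leaves $E$ unchanged. Up to constant phase factors, which we drop,
the functions $F^\pm(U_\pm/\lambda_\pm,\cdot)$ then become
$G^\pm(u_\pm,\theta,\varphi_\pm)$. They no longer depend on $T$, and their modes
are $c^\pm_\ell\e^{\pm i\omega_\pm s}$. The two cut-off functions become
$\chi_\pm(u_\mp\pm T)$. Hence the translated test functions, which we call
$f^\pm$, are supported within a bounded distance of $s=\mp T/2$.

Let $\psi=\gamma^{-1}E^{\rm ret}f^+$ and
$\Theta(u_-)=\int_{-\infty}^{u_-+T}\chi_+$. By (\ref{L}) and (\ref{split}),
$$
 \cL(\Theta G^+-\psi)=Nj[\Theta,G^+]\,,\qquad \cL G^+=Nj[1,G^+]\,.
$$
Both functions $j$ are bounded in $L^2(dt\,do)$ by $C\|G^+\|_{H^2}$, uniformly
in $s\le0$ and $T$, and they coincide for $s\ge-T/2+C$. Consider
\begin{equation}\label{d}
 d=\big(c_\ell^+\overline{J_+}-G^+_{\omega\ell}\big)
 +\big(\Theta G^+-\psi\big)_{\omega\ell}\,.
\end{equation}
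As $s\to-\infty$, the first bracket and its derivative are $O(N)$, and the
second bracket vanishes. Near $s=0$ we have
$d=c^+_\ell\overline{J_+}-\psi_{\omega\ell}$ once $T$ is large. We apply
Lemma~\ref{energy}, followed by Minkowski's inequality and Plancherel's theorem.
This shows that the Cauchy data of $d$ at $s=0$, as square integrable functions
of $(\omega,\ell)$, have norm at most
$$
 C\int_{-\infty}^{-T/2+C}N^{1/2}ds\ \to\ 0\,.
$$
So the modes of the Cauchy data of $\psi^+=\gamma^{-1}Ef^+$ at $s=0$ converge in
$L^2$ to the data of $c^+_\ell\overline{J_+}$. The same estimate, applied to the
first bracket in (\ref{d}) alone, bounds the norm of these limiting data by
$C\|G^+\|_{H^2}$.

With $E^{\rm adv}$ and the half-line $s\ge0$ one finds likewise that the modes
of the data of $\psi^-=\gamma^{-1}Ef^-$ converge to the data of $c_\ell^-J_-$,
whose norm is at most $C\|G^-\|_{H^2}$. Both assertions now follow from Green's
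formula,
$$
 |E(\overline{f^-},f^+)|=\Big|\int_{s=0}\big(\overline{\psi^-}\,\partial_s\psi^+
 -\psi^+\,\partial_s\overline{\psi^-}\big)\,dt\,do\Big|\,. \qedhere
$$
\end{proof}

\begin{Cor}\label{crit}
Let $\cO\subset S^2$ be open. Suppose that
\begin{equation}\label{viol}
 \sum_\ell B_\ell^2\,|\langle S_\ell,Y\rangle|^2>B_{\max}^2\,\|Y\|^2
\end{equation}
for some $Y\in\cD(\cO)$ and some $m,\omega$ with $\omega_\pm>0$. Then there are
interior profiles $F^+\in\cD(\bR\times S^2)$, of azimuthal number $m$, and
$F^-\in\cD(\bR\times\cO)$ such that
\begin{equation}\label{excess}
 {\sf E}(G^-,G^+)>\sqrt{q(F^+)\,q(F^-)}
 +\sqrt{q(\overline{F^+})\,q(\overline{F^-})}\,.
\end{equation}
\end{Cor}
\begin{proof}
Assume that the opposite inequality holds for all such profiles. By
(\ref{planck}) and Prop.~\ref{comm}, both sides are continuous functions of
$G^\pm\in H^2$. The inequality therefore extends to the functions given by
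$$
 \widehat{G^-}(\omega_-)=1_A(\omega)\,Y\,,\qquad
 \widehat{G^+}(-\omega_+)=1_A(\omega)\sum_{\ell\le L}
 \cW_\ell\,\langle S_\ell,Y\rangle\,S_\ell\,,
$$
where $L\in\bN$ and $1_A$ is the indicator function of a short interval $A$
around the given frequency. Divide by $|A|$ and let $A$ shrink. The left-hand
side tends to $Z=\sum_{\ell\le L}|\cW_\ell|^2|\langle S_\ell,Y\rangle|^2$. By
(\ref{planck}), the quotients $q/|A|$ for $F^+$, $F^-$, $\overline{F^+}$ and
$\overline{F^-}$ tend respectively to
$$
 2\omega_+n_+Z\,,\quad 2\omega_-(n_-+1)\|Y\|^2\,,\quad
 2\omega_+(n_++1)Z\,,\quad 2\omega_-n_-\|Y\|^2\,.
$$
Hence $Z\le4\omega_+\omega_-B_{\max}^2\|Y\|^2$ for every $L$, contrary to
(\ref{viol}).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Reflection at high frequency}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
We now show that (\ref{viol}) can be achieved on every open set
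$\cO\ne\emptyset$. In terms of $R=\gamma J$, the equation
$\cL_{\omega\ell}J=0$ reads $\cR_\Delta R=\eta R$ with $\eta=\eta_\ell$. Here we
write, for a polynomial $\sP$,
\begin{equation}\label{rad}
 \cR_\sP=\partial_r\sP\partial_r+\frac{K^2}{\sP}-\mu^2r^2\,,\qquad
 K=\Xi\left(\omega(r^2+a^2)-am\right).
\end{equation}
We use the following frequencies. If $a=0$, we take $m=0$ and $\omega\to\infty$,
and put $b=0$. If $a>0$, we fix $b\in(0,a)$ and take $\omega=am/(a^2-b^2)$ with
$m\to\infty$. In both cases
\begin{equation}
 K=k(r^2+b^2)\,,\qquad k=\Xi\omega\to\infty\,.
\end{equation}

Let $X=\Delta/(r^2+b^2)$, and let $\sigma(r)$ be a primitive of $1/X$ which is
real on $(r_-,r_+)$. Because the zeros of $\Delta$ are real, $\sigma$ is
holomorphic in the upper half-plane. It is continuous up to the real axis away
from these zeros. Put
\begin{equation}
 \sigma_0=\sigma(ib)\,,\qquad\tau_0=-\im\sigma_0\,,\qquad
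 \tau_\pm=\pi/|X'(r_\pm)|\,.
\end{equation}
From (\ref{fact}) we get $\tau_-<\tau_+$. Moreover
$\pi\omega_\pm/\kappa_\pm=2k\tau_\pm$, so that $\omega_\pm>0$ and
\begin{equation}\label{Bmax}
 B_{\max}=\e^{-2k\tau_-}(1+o(1))\qquad\mbox{as }k\to\infty\,.
\end{equation}

\begin{Lemma}\label{strip}
One has $\tau_0=\tau_-$ if $b=0$, and $0<\tau_0<\tau_-$ if $b>0$. The inverse
function $r(\sigma)$, defined at first for real $\sigma$, extends
holomorphically to all points of the strip $-\tau_0\le\im\sigma\le0$ except
$\sigma_0$, and omits the values $\pm ib$ there. It maps the open strip into the
upper half-plane. It tends to $ib$ as $\sigma\to\sigma_0$, and exponentially to
$r_\pm$ as $\re\sigma\to\mp\infty$.
\end{Lemma}
\begin{proof}
The function $r(\sigma)$ solves $dr/d\sigma=X(r)$. Since $\deg\Delta\le4$, the
vector field $X\partial_r$ is holomorphic on the Riemann sphere with $\pm ib$
removed. Along a horizontal line a solution is a trajectory of this field. A
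trajectory which meets $\bR\cup\{\infty\}$ stays in that set as long as it
exists.

The function $\exp(\pm\pi\sigma/\tau_\pm)$ is a holomorphic coordinate at
$r_\pm$ which is real on the real axis. Hence $r(\sigma)$ extends to the
half-planes $\pm\re\sigma<-C$. There it lies in the upper half-plane for
$-\tau_\pm<\im\sigma<0$, and it is real for $\im\sigma=-\tau_\pm$.

Let $\tau\in(0,\tau_-]$ be maximal such that the solution extends to
$-\tau<\im\sigma\le0$. By the preceding remarks, it maps the interior of this
strip into the upper half-plane, where it is inverse to $\sigma(r)$. Let
$\sigma_1$ be a point of the line $\im\sigma=-\tau$. By the local existence
theorem, the solution extends across $\sigma_1$ unless $r(\sigma)\to ib$ as
$\sigma\to\sigma_1$, and in that event $\sigma_1=\sigma_0$.

This event must occur. Otherwise the solution would extend to a wider strip, so
that $\tau=\tau_-$. The trajectory on $\im\sigma=-\tau_-$ would then be real at
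its right end and, as $\tau_-<\tau_+$, non-real at its left end, which is
impossible. Thus $\tau=\tau_0$.

If $b>0$, a real trajectory cannot tend to $ib$. Hence $\tau_0<\tau_-$, and both
boundary rays issuing from $\sigma_0$ are mapped into the upper half-plane. If
$b=0$, passing above the pole of $1/X$ at $r_-$ gives $\im\sigma(0)=-\tau_-$.
The right ray is then mapped onto $(0,r_-)$, and the left one into the upper
half-plane.
\end{proof}

For $\psi=(r^2+b^2)^{1/2}R$ the radial equation becomes
\begin{equation}\label{schr}
 \partial_\sigma^2\psi+(k^2-V)\psi=0\,,\qquad
 V=\frac{X(\eta+\mu^2r^2)}{r^2+b^2}
 +\frac{\partial_\sigma^2(r^2+b^2)^{1/2}}{(r^2+b^2)^{1/2}}\,.
\end{equation}
The potential is a rational function of $r$. It vanishes at $r_\pm$, and its
only finite poles are $\pm ib$. Up to constant factors, $J_\pm$ correspond to the
solutions $\psi_\pm=\e^{-ik\sigma}y_\pm$ for which $y_\pm$ is analytic at
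$r_\pm$ with value 1. On the real axis write
\begin{equation}\label{AB}
 \psi_+=\alpha\psi_-+\beta\,\overline{\psi_-}\,.\qquad\mbox{Then}\quad
 |\beta|=B_\ell\,,\quad|\alpha|^2=1+B_\ell^2\,.
\end{equation}
Indeed, $B_\ell^2$ is the squared modulus of the Wronskian of $J_+,J_-$, divided
by the moduli of the Wronskians of $J_+,\overline{J_+}$ and of
$J_-,\overline{J_-}$. This quotient does not depend on the normalizations or on
the variable used.

Along a path which starts horizontally at $\re\sigma=\mp\infty$ we have
\begin{equation}\label{volt}
 y_\pm(\sigma)=1+\int^\sigma\frac{\e^{2ik(\sigma-\sigma')}-1}{2ik}\,
 V(\sigma')\,y_\pm(\sigma')\,d\sigma'\,.
\end{equation}
If $\im\sigma$ is non-decreasing along the path, the kernel is bounded by $1/k$,
and iteration gives
\begin{equation}\label{LG}
 |y_\pm(\sigma)-1|\le\exp\Big(\frac1k\int^\sigma|V|\,|d\sigma'|\Big)-1\,.
\end{equation}

\begin{Prop}\label{static}
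Let $a=0$. Then $B_\ell/B_{\max}\to\sqrt3$ as $k\to\infty$, for each fixed
$\ell$.
\end{Prop}
\begin{proof}
Here $\eta=\ell(\ell+1)$, so $V$ does not depend on $k$. Near $r=0$ we have
$X\sim Q^2r^{-2}$ and $\sigma-\sigma_0\sim r^3/3Q^2$, whence
$V\sim-2Q^4r^{-6}\sim-\frac29(\sigma-\sigma_0)^{-2}$. By Lemma~\ref{strip},
$|V|\le C|\sigma-\sigma_0|^{-2}$ on the whole strip.

Put $\sigma=\sigma_0+\zeta/k$. On the line $\im\zeta=1$, the function $k^{-2}V$
tends to $-\frac29\zeta^{-2}$ in $L^1$, by dominated convergence. It follows from
(\ref{volt}) that $\e^{ik\sigma_0}\psi_\pm$ converge on this line, together with
their $\zeta$-derivatives, to the solutions of
$$
 \Phi''+\Big(1+\frac{2}{9\zeta^2}\Big)\Phi=0\,,\qquad
 \Phi_\pm\sim\e^{-i\zeta}\quad\mbox{as }\re\zeta\to\mp\infty\,.
$$
Up to a phase factor, $\Phi_-=(\pi\zeta/2)^{1/2}H^{(2)}_{1/6}(\zeta)$. The Hankel
functions satisfy \cite[Ch.~7]{Olv}
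$$
 H^{(2)}_\nu(\e^{i\pi}\zeta)=2\cos(\pi\nu)\,H_\nu^{(2)}(\zeta)
 +\e^{i\pi\nu}H^{(1)}_\nu(\zeta)\,.
$$
So, as $\re\zeta\to-\infty$, the coefficient of $\e^{i\zeta}$ in $\Phi_-$ has
modulus $2\cos(\pi/6)=\sqrt3$, and the Wronskian of $\Phi_+,\Phi_-$ has modulus
$2\sqrt3$. By (\ref{AB}) the Wronskian of $\psi_+,\psi_-$ with respect to $\sigma$
has modulus $2kB_\ell$. Therefore $\e^{2k\tau_0}B_\ell\to\sqrt3$. Since
$\tau_0=\tau_-$, the claim follows from (\ref{Bmax}).
\end{proof}

For $a>0$ we use the fact that the angular operator is the radial operator with
$M=Q=0$, taken on the imaginary axis. From (\ref{A}) and (\ref{rad}) one checks
that
\begin{equation}\label{dual}
 \cA_\omega\big(\e^{im\varphi}R(ia\cos\theta)\big)
 =\e^{im\varphi}(\cR_DR)(ia\cos\theta)\,.
\end{equation}
Let $\sP$ be $\Delta$ or $D$; neither vanishes at $ib$. Put $z=r+ib$, and let
$\sigma_\sP$ be a primitive of $(r^2+b^2)/\sP$ near $ib$. A direct calculation
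gives
\begin{equation}\label{conj}
 z\,\e^{ik\sigma_\sP}(\cR_\sP-\eta)\big(z^{-1}\e^{-ik\sigma_\sP}h\big)
 =Lh+ch-2ik(r^2+b^2)h'-(\eta-2bk)h\,,
\end{equation}
where primes now denote derivatives in $r$, and
\begin{equation}
 Lh=z^2(\sP z^{-2}h')'\,,\qquad c=2\sP z^{-2}-\sP'z^{-1}-\mu^2r^2\,.
\end{equation}
We define two numbers, and a function $h_1$ which is holomorphic near $ib$, by
\begin{equation}\label{beta}
 \beta_0(\sP)=c(ib)\,,\qquad h_1'=\frac{c-\beta_0(\sP)}{2i(r^2+b^2)}\,,\qquad
 \beta_1(\sP)=(Lh_1)(ib)\,.
\end{equation}

\begin{Lemma}\label{differ}
The pairs $(\beta_0(\Delta),\beta_1(\Delta))$ and $(\beta_0(D),\beta_1(D))$ are
different.
\end{Lemma}
\begin{proof}
Passing from $D$ to $\Delta$ adds $(2Q^2+2M(ib-r))z^{-2}$ to $c$. Hence
$\beta_0(\Delta)-\beta_0(D)=-Q^2/2b^2$, which settles the case $Q\ne0$.

Let $Q=0$. Then the same passage adds $iMz^{-3}$ to $h_1'$. Writing $h_1$ for
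the function belonging to $D$, we get
$$
 \beta_1(\Delta)-\beta_1(D)=z^2\big(iMDz^{-5}-2Mrz^{-2}h_1'
 -2iM^2rz^{-5}\big)'\Big|_{r=ib}\,.
$$
On the imaginary axis $D$ is real, while $r$, $z$ and $h_1'$ are imaginary. The
first two terms in the bracket are thus real there, and their contribution is
imaginary. The third term contributes the real number
$-2iM^2(1-\frac52)(2ib)^{-3}=-3M^2/8b^3$, which is not zero.
\end{proof}

\begin{Prop}\label{rot}
Let $a>0$. Consider a sequence of modes with $k\to\infty$ for which
$\eta=2bk+O(1)$ and $B_\ell=O(\e^{-2k\tau_-})$. Then, along a subsequence,
\begin{equation}\label{exp}
 \eta=2bk+\beta_0(\Delta)+\beta_1(\Delta)k^{-1}+O(k^{-2})\,.
\end{equation}
\end{Prop}
\begin{proof}
The radial equation has no singular point in the upper half-plane. Therefore
$$
 h=z\,\e^{ik\sigma}(r^2+b^2)^{-1/2}\psi_+=z\,(r^2+b^2)^{-1/2}y_+
$$
is holomorphic there, and the right-hand side of (\ref{conj}) vanishes for this
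$h$ and $\sP=\Delta$. The main point is to show that $h$ is bounded near $ib$,
uniformly in $k$.

The function $\sigma-\sigma_0$ has a double zero at $ib$. For small
$\varepsilon>0$, the equation
$\sigma=\sigma_0+\varepsilon\e^{i\vartheta}$ with
$-3\pi/2\le\vartheta\le5\pi/2$ thus describes a simple closed curve $\Gamma$
around $ib$. We choose the branch on which $0<\vartheta<\pi$ corresponds to the
strip of Lemma~\ref{strip}. Let $\Gamma_+$ and $\Gamma_-$ be the arcs
$\vartheta\ge\pi/2$ and $\vartheta\le\pi/2$.

For small $\varepsilon$, the function $r(\sigma)$ continues across the left
boundary ray of the strip down to $\im\sigma=-\tau_0-\varepsilon$, with values in
the upper half-plane. Near $\sigma_0$ and near infinity this follows from the
local coordinates $(\sigma-\sigma_0)^{1/2}$ and $\exp(\pi\sigma/\tau_+)$, and in
between from compactness. The horizontal ray at this height, coming from the
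left, meets $\Gamma_+$ at $\vartheta=3\pi/2$. From there every point of
$\Gamma_+$ is reached along $\Gamma_+$ with increasing $\im\sigma$. In the same
way $\Gamma_-$ is reached from the right, through $\vartheta=-\pi/2$. Since
$\eta=O(k)$, we have $\int|V|\,|d\sigma|=O(k)$ on these paths. By (\ref{LG}),
$y_\pm=O(1)$ on $\Gamma_\pm$.

Let $\tilde\psi$ be the analytic continuation of $\overline{\psi_-}$ from the
real axis. It satisfies the analogue of (\ref{volt}) with $-k$ in place of $k$.
Used on a horizontal ray, this gives
$|\tilde\psi|+k^{-1}|\partial_\sigma\tilde\psi|\le C\e^{k(\tau_0-\varepsilon)}$ at
the point $\vartheta=\pi/2$. Along $\Gamma_-$, whose length in the variable
$\sigma$ is $2\pi\varepsilon$, this quantity grows at most at the rate
$k+|V|/k$. Hence
$|\e^{ik\sigma}\tilde\psi|\le C\e^{2k(\tau_0+\pi\varepsilon)}$ on $\Gamma_-$, and
(\ref{AB}) yields
$$
 |y_+|\le|\alpha|\,|y_-|+C\e^{-2k(\tau_--\tau_0-\pi\varepsilon)}
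 \qquad\mbox{on }\Gamma_-\,.
$$
We fix $\varepsilon$ with $\pi\varepsilon<\tau_--\tau_0$, which is possible by
Lemma~\ref{strip}. Then $h$ is uniformly bounded on all of $\Gamma$, and by the
maximum principle also inside $\Gamma$.

By (\ref{LG}), $y_+$ is uniformly bounded on the strip
$-\tau_0+\varepsilon/2<\im\sigma<0$, and $|y_+-1|\le1/2$ on a left portion of it
which does not depend on $k$. Pass to a subsequence along which $y_+$ converges
on this strip and $h$ converges inside $\Gamma$, locally uniformly. The limit of
$y_+$ is not identically zero. The two domains overlap, so the same is true of
the limit of $h$.

We now use the equation
\begin{equation}\label{transport}
 2ik(r^2+b^2)h'=Lh+(c-\eta+2bk)h
\end{equation}
on successively smaller discs around $ib$. Derivatives are controlled by
Cauchy's estimates, and division by $r^2+b^2$ by the maximum principle. The
right-hand side is bounded, so $h'=O(k^{-1})$. The limit of $h$ is therefore a
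non-zero constant, and we may normalize $h(ib)=1$. Then $h=1+O(k^{-1})$ and
$Lh=O(k^{-1})$. At $r=ib$, equation (\ref{transport}) says that
\begin{equation}\label{eval}
 \eta-2bk=\beta_0(\Delta)+(Lh)(ib)\,.
\end{equation}
So the right-hand side of (\ref{transport}) is $c-\beta_0(\Delta)+O(k^{-1})$,
whence $h'=k^{-1}h_1'+O(k^{-2})$. Inserting this in (\ref{eval}) gives
(\ref{exp}).
\end{proof}

\begin{Cor}\label{always}
For every non-empty open set $\cO\subset S^2$ there are $Y\in\cD(\cO)$ and
$m,\omega$ with $\omega_\pm>0$ such that (\ref{viol}) holds. (If $a=0$, the polar
axis is chosen to pass through $\cO$.)
\end{Cor}
\begin{proof}
If $a=0$, take $m=0$ and any axisymmetric $Y\ne0$ in $\cD(\cO)$. By
Prop.~\ref{static} and Fatou's lemma, the quotient of the two sides of
(\ref{viol}) has lower limit at least 3 as $k\to\infty$.

Let $a>0$. Choose $(\theta_0,\varphi_0)\in\cO$ off the axis and off the equator.
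By the symmetry $\theta\mapsto\pi-\theta$ we may assume $\theta_0<\pi/2$, and we
put $b=a\cos\theta_0$. With $\sP=D$ in (\ref{conj})--(\ref{beta}), let $h_2$ be a
solution near $ib$ of
$$
 2i(r^2+b^2)h_2'=Lh_1+(c-\beta_0(D))h_1-\beta_1(D)\,.
$$
It is holomorphic because the right-hand side vanishes at $ib$. For
$$
 h=1+k^{-1}h_1+k^{-2}h_2\,,\qquad \eta^*=2bk+\beta_0(D)+\beta_1(D)k^{-1}\,,
$$
the right-hand side of (\ref{conj}) with $\eta=\eta^*$ is $O(k^{-2})$.

On the axis $r=ix$, the function $-i\sigma_D$ has the $x$-derivative
$(b^2-x^2)/D(ix)$, so $|\e^{-ik\sigma_D}|$ has a strict local maximum at $x=b$.
Choose non-negative cut-off functions $\chi_1(\theta)$ and $\chi_2(\varphi)$,
equal to 1 near $\theta_0$ and $\varphi_0$, whose product has small support in
$\cO$. Put
$$
 Y_0=\chi_1(\theta)\,\e^{im\varphi}\big(z^{-1}\e^{-ik\sigma_D}h\big)(ia\cos\theta)\,,
 \qquad Y=\chi_2(\varphi)\,Y_0\,.
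$$
The terms involving derivatives of $\chi_1$ are exponentially small relative to
$\|Y_0\|$. So (\ref{dual}) gives
$\|(\cA_\omega-\eta^*)Y_0\|\le Ck^{-2}\|Y_0\|$. Consequently the eigenvalues with
$|\eta_\ell-\eta^*|\le2Ck^{-2}$ carry at least three quarters of $\|Y_0\|^2$.

The component of $Y$ with azimuthal number $m$ is a fixed positive multiple of
$Y_0$, and $\|Y\|/\|Y_0\|$ is fixed as well. If (\ref{viol}) failed for all large
$m$, we could therefore select for each of them an index $\ell$ with
$$
 \eta_\ell=\eta^*+O(k^{-2})\,,\qquad B_\ell=O(B_{\max})\,.
$$
By (\ref{Bmax}), Prop.~\ref{rot} applies to these modes. It gives
$\beta_0(\Delta)=\beta_0(D)$ and $\beta_1(\Delta)=\beta_1(D)$, in contradiction
with Lemma~\ref{differ}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{States at the Cauchy horizon}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
We can now prove the main result. Recall that the only assumptions on the
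parameters are $M>0$, $\Lambda\ge0$ and the existence of the two non-degenerate
horizons $0<r_-<r_+$, and that $\mu^2$ is any real number.

\begin{Thm}\label{main}
Let $\cC$ be a cross-section of the event horizon $\cH_+$, and let $p$ be any
point of the Cauchy horizon $\cH_-$.
\\[6pt]
(a)\quad No two-point function on $\cI$ is Hadamard both at $\cC$ and at $p$.
\\[6pt]
(b)\quad More precisely, let $\cN$ be a globally hyperbolic neighbourhood of $p$.
There are a number $\delta>0$ and an interior testing family $(g_\lambda)$ at
$\cH_-$, with base in $\cN$, such that
\begin{equation}\label{gap}
 \liminf_{\lambda\to0}\ \max\big\{(w-w_0)(\bar g_\lambda,g_\lambda),\
 (w-w_0)(g_\lambda,\bar g_\lambda)\big\}\ \ge\ \delta
\end{equation}
for every two-point function $w$ on $\cI$ which is Hadamard at $\cC$ and every
Hadamard two-point function $w_0$ on $\cN$.
\\[6pt]
(c)\quad No state on the Weyl algebra of $\cI$ is locally normal both at $\cC$
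and at $p$.
\end{Thm}
\begin{proof}
Statement (a) follows from (b).
\\[6pt]
(b) Choose a base $\{0\}\times\overline I\times\overline\cO$ around $p$ inside
$\cN$. Corollaries \ref{always} and \ref{crit} provide interior profiles $F^\pm$
satisfying (\ref{excess}). Fix $\delta>0$ so small that
\begin{equation}\label{room}
 {\sf E}(G^-,G^+)>\sqrt{q(F^+)\,(q(F^-)+\delta)}
 +\sqrt{q(\overline{F^+})\,(q(\overline{F^-})+\delta)}\,,
\end{equation}
and let $(g_\lambda)$ be a testing family with the chosen base and with profile
$F^-$. These choices involve neither $w$ nor $w_0$.

Given $w$, take a testing family $(f_\lambda)$ at $\cH_+$ with profile $F^+$,
whose base lies in the neighbourhood of $\cC$ provided by $(H)$. Write
$f=f_{\lambda_+}$ and $g=g_{\lambda_-}$, where $\lambda_\pm=\e^{-\kappa_\pm T}$.
By (\ref{ccr}) and the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
 |E(\bar g,f)|=|w(\bar g,f)-w(f,\bar g)|
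 \le|f|_w\,|g|_w+|\bar f|_w\,|\bar g|_w\,.
\end{equation}
As $T\to\infty$, the left-hand side tends to ${\sf E}(G^-,G^+)$ by
Prop.~\ref{comm}. By Prop.~\ref{scal}(a), $|f|_w^2\to q(F^+)$ and
$|\bar f|^2_w\to q(\overline{F^+})$. In view of (\ref{room}), for each large $T$
at least one of the inequalities
$$
 |g|_w^2>q(F^-)+\delta\,,\qquad|\bar g|_w^2>q(\overline{F^-})+\delta
$$
must hold. On the other hand, Prop.~\ref{scal}(a) gives $|g|^2_{w_0}\to q(F^-)$
and $|\bar g|_{w_0}^2\to q(\overline{F^-})$. This proves (\ref{gap}).
\\[6pt]
(c) Suppose that $\rho$ is such a state. Choose $f$ and $g$ as above, with bases
in the neighbourhoods provided by $(LN)$. Their real and imaginary parts,
$f=f_1+if_2$ and $g=g_1+ig_2$, belong to testing families with real profiles. For
$\varepsilon>0$ we replace the field operators by the bounded operators
$$
 A_f=\frac{W(\varepsilon f_1)-1}{i\varepsilon}
 +i\,\frac{W(\varepsilon f_2)-1}{i\varepsilon}
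$$
and the similarly defined $A_g$. In place of (\ref{CS}) we have
\begin{equation}\label{CS2}
 |\rho([A_g^*,A_f])|\le\sqrt{\rho(A_f^*A_f)\,\rho(A_g^*A_g)}
 +\sqrt{\rho(A_fA_f^*)\,\rho(A_gA_g^*)}\,.
\end{equation}
We let first $T\to\infty$ and then $\varepsilon\to0$.

By the Weyl relations, $A_f^*A_f$ is a linear combination, with bounded
coefficients, of Weyl operators of testing families at $\cH_+$. By
Prop.~\ref{scal}(b), its expectation values in $\rho$ and in the quasifree
reference state have the same limit as $T\to\infty$. If $w$ is the two-point
function of the reference state, the latter expectation value is
$|f|^2_w+O(\varepsilon^2)$, uniformly in large $T$, since the numbers
$w(f_j,f_l)$ stay bounded. So $\rho(A_f^*A_f)$ tends to $q(F^+)$ in the double
limit. The other three factors are treated in the same way, and the right-hand
side of (\ref{CS2}) tends to the right-hand side of (\ref{excess}).

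The numbers $E(g_j,f_l)$ stay bounded, by Prop.~\ref{comm} applied to $F^-$ and
to $\overline{F^-}$. We have
$$
 \varepsilon^{-2}[W(-\varepsilon g_j),W(\varepsilon f_l)]
 =\varepsilon^{-2}\big(1-\e^{i\varepsilon^2E(g_j,f_l)}\big)\,
 W(-\varepsilon g_j)W(\varepsilon f_l)\,.
$$
By Prop.~\ref{scal}(b), the expectation value of each of the two unitaries on the
right tends to 1 in the double limit, and hence so does that of their product.
Thus $\rho([A_g^*,A_f])+iE(\bar g,f)$ tends to zero, and the left-hand side of
(\ref{CS2}) tends to ${\sf E}(G^-,G^+)$. This contradicts (\ref{excess}).
\end{proof}

If $w$ is Hadamard throughout $\cI$ and the commutator functions of $\cN$ and
$\cI$ agree on $\cN\cap\cI$, then $w-w_0$ is smooth there. Up to terms which are
regular at $\cH_-$, it is the function from which the expected stress-energy
tensor is obtained by point-splitting. The theorem bounds its singularity from
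below.

\begin{Cor}
Let $w$, $w_0$ and $\cN$ be as in Thm.~\ref{main}(b), and suppose that $w-w_0$
is of class $C^2$ on $(\cN\cap\cI)^2$.
\\[6pt]
(a)\quad $w-w_0$ has no continuous extension to $(\cN\cap(\cI\cup\cH_-))^2$.
\\[6pt]
(b)\quad There is a number $\delta'>0$, independent of $w$ and $w_0$, such that
\begin{equation}
 \liminf_{\lambda\to0}\ \lambda^2\!\!\sup_{x,x'\in\supp g_\lambda}
 \big|\partial_{U_-}\partial_{U'_-}(w-w_0)(x,x')\big|\ \ge\ \delta'\,.
\end{equation}
On $\supp g_\lambda$ the coordinate $|U_-|$ is comparable to $\lambda$.
\end{Cor}
\begin{proof}
(a) By (\ref{f}), the measures $g_\lambda\,\dvol$ have bounded total variation.
Their integral along each $U_-$-line vanishes, and their supports shrink to the
base. So $g_\lambda\otimes\bar g_\lambda$ and $\bar g_\lambda\otimes g_\lambda$
tend to zero on every function which is continuous up to $\cH_-$. For $w-w_0$
this is excluded by (\ref{gap}).
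\\[6pt]
(b) Integrate by parts in $U_-$ and $U_-'$ in (\ref{gap}), and use that
$F^-(U_-/\lambda,\cdot)$ has $L^1$-norm proportional to $\lambda$.
\end{proof}

\noindent
{\it Remarks.} (i) The proof uses the state only near $\cC$ and near $p$. It
therefore also applies to states given on a causally convex open subset of $\cI$
which contains the interior sides of these two neighbourhoods. An example is the
electrovacuum part of a black hole formed by a collapsing spherical charged
body.
\\[6pt]
(ii) In an eternal black hole the Cauchy horizon has a second branch. The
isometry $(t,\varphi)\mapsto(-t,-\varphi)$ carries $\cH_-$ to this branch and
$\cH_+$ to the second event horizon. A state which is Hadamard at both event
horizons is thus singular at every point of both branches.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Summary and outlook}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
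Regularity of a state at a horizon fixes the asymptotic fluctuations of the
testing families located there. The field equation fixes the asymptotic
commutator of families located at different horizons. In a subextremal charged or
rotating black hole with $\Lambda\ge0$, these two sets of data violate the
Cauchy--Schwarz inequality. No state of the Klein--Gordon field is therefore
regular both at the event horizon and at any point of the Cauchy horizon. The
obstruction lies entirely in the interior. It is unaffected by the decay rates
which govern the classical problem, and it cannot be removed by sending in
radiation from outside.

Two limitations should be kept in mind. First, our lower bound concerns the
point-split flux. We have not shown that the coefficient $C$ of the expected flux
at coinciding points is generically non-zero. The numerical results quoted in the
Introduction indicate that $C$ vanishes for special parameters, and
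Thm.~\ref{main} shows that the state is singular in those cases too. Second, the
metric is kept fixed, so nothing is claimed about back-reaction.

The argument of Section 3 needs little more than two Killing horizons and a
separable wave equation between them. It would be interesting to carry it over to
charged fields, to fields with spin and to negative cosmological constant, where
in each case the analogue of (\ref{intro}) has to be examined afresh. A harder
question is whether the asymptotic commutator persists in a dynamical black hole
which only settles down to one of the metrics considered here.

\end{document}
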